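\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\GE}{\mathrm{GE}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\ul}{\underline}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{On converses to the residue method for period integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

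\begin{abstract}
Pollack, Wan and Zydor showed, for six spherical varieties, that a nonzero period forces an L-function to have a nonzero central value or a pole. We prove converses for the model $(\SO_5,\SO_3\times\SO_2)$, where local root numbers enter, and for the Jacquet--Guo model of $\GL_4$, where the quadratic field is allowed to vary. We show that a symplectic L-function of degree $4$ or $6$ with nonzero central value has infinitely many quadratic twists with nonzero central value. We also remove the auxiliary hypotheses from their theorems on $\GE_6$.
\end{abstract}

\maketitle

\section{Introduction and main results}
Let $k$ be a number field with adele ring $\BA$, and write $[H]=H(k)\backslash H(\BA)$. If $\phi$ is a cusp form on a reductive group $G$ and $H\subset G$, we write $\CP_H(\phi)$ for the integral of $\phi$ over $[H]$, taken modulo the center of $G$. For six pairs $(G,H)$, Pollack, Wan and Zydor \cite{PWZ} proved that the nonvanishing of $\CP_H$ on a cuspidal representation implies a condition on one of its L-functions.

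In this paper we ask how far these implications can be reversed, and whether their side hypotheses are needed. We treat three of the six pairs. For recent work on the other three, see \cite{CG,LXZ} for the unitary group, \cite{CGT} for $\GL_4\times\GL_2$, and \cite[\S1.5]{MaW} for the even orthogonal group.

\subsection{The main results}
L-functions without a superscript are complete. A \emph{symplectic representation} of $\GL_{2n}(\BA)$ will mean an isobaric sum $\Pi=\Pi_1\boxplus\cdots\boxplus\Pi_\nu$ of distinct unitary cuspidal representations such that each $L(s,\Pi_i,\wedge^2)$ has a pole at $s=1$. These are exactly the lifts of the generic cuspidal representations $\pi$ of the split group $\SO_{2n+1}$, and $L(s,\pi)=L(s,\Pi)$ \cite{CKPSS,GRS}. For $d\in k^\times$, let $\chi_d$ be the character attached to $k(\sqrt d)$. We twist $\pi$ by $\chi_d$ through the spinor norm.

\subsubsection{The model $(\SO_{2n+1},\SO_{n+1}\times\SO_n)$}
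Let $\pi$ be a generic cuspidal representation of $\SO_{2n+1}(\BA)$ with lift $\Pi$. Call $\pi$ \emph{distinguished} if $\CP_H\ne0$ on $\pi$ for some form $H$ of $\SO_{n+1}\times\SO_n$. By \cite[Theorem 1.2]{PWZ}, this implies $L(1/2,\pi)\neq0$. For $n=1$ the converse is due to Waldspurger. Our first theorem concerns $n=2$.

\begin{thm}\label{main SO5}
Let $n=2$, let $H=\SO_3\times\SO_2$ be split, and let $\chi$ be a unitary Hecke character. Let $\CP_{H,\chi}$ be the period against the character $\chi$ of the factor $\SO_2=\GL_1$. If $\CP_{H,\chi}\neq0$ on $\pi$, then
\begin{equation}\label{cond}
L(1/2,\pi)\neq0\qquad\text{and}\qquad\epsilon(1/2,\pi_v)=\chi_v(-1)\ \text{ for all places }v.
\end{equation}
Conversely, \eqref{cond} implies that $\CP_{H,\chi}\neq0$ on $\pi$ in each of the following cases.
\begin{enumerate}
\item[(a)] $\chi=1$, and at some finite place the parameter of $\pi_v$ is not a sum of two $2$-dimensional symplectic representations (for example, $\pi_v$ is Steinberg).
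\item[(b)] $\chi=1$ and $\Pi$ is not cuspidal.
\item[(c)] $\chi^2\neq1$, or $\Pi\not\simeq\Pi\otimes\chi$.
\end{enumerate}
\end{thm}

In every rank, the converse holds along the quadratic twists of a distinguished representation.

\begin{thm}\label{main family}
Let $n\geq2$ and assume that $\pi$ is distinguished. Let $S$ be a finite set of places containing the archimedean and dyadic places and those where $\pi$ is ramified. Let $d\in k^\times$ be a square at all $v\in S$. Then $\pi\otimes\chi_d$ is distinguished if and only if $L(1/2,\pi\otimes\chi_d)\neq0$. If $n=2$ or $3$, this happens for infinitely many such characters $\chi_d$.
\end{thm}

\begin{rmk}
These results fall short of a criterion for distinction in all ranks, which we do not know how to prove. Even for $n=2$ and $\chi=1$, we leave open the case where $\Pi$ is cuspidal and all its finite local parameters decompose as in (a). Everywhere unramified cuspidal $\Pi$ belong to this case. Two residues in our argument may then cancel.
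\end{rmk}

Theorems \ref{main SO5} and \ref{main family} are proved in Section \ref{sec SO}. The last assertion of Theorem \ref{main family} uses Theorem \ref{main twists} below.

\subsubsection{The Jacquet--Guo model}
Let $\Pi$ be a cuspidal representation of $\GL_{2n}(\BA)$ with trivial central character. By \cite[Theorem 1.8]{PWZ}, if $\Pi$ has a nonzero period over $\Res_{k'/k}\GL_n$ for a quadratic field $k'$, then $\Pi$ is symplectic and $L(1/2,\Pi)\neq0$. For a fixed $k'$ the period also detects the twist of $\Pi$ by the character of $k'/k$; see Matringe, Offen and Yang \cite{MOY}. Reversing the implication therefore means producing a nonvanishing quadratic twist.

\begin{thm}\label{main twists}
Let $\Pi$ be a symplectic representation of $\GL_4(\BA)$ or $\GL_6(\BA)$ with $L(1/2,\Pi)\neq0$, and let $S$ be a finite set of places. Then $L(1/2,\Pi\otimes\chi_d)\neq0$ for infinitely many quadratic characters $\chi_d$ that are trivial at all $v\in S$.
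\end{thm}

\begin{thm}\label{main JG}
For a cuspidal representation $\Pi$ of $\GL_4(\BA)$ with trivial central character, the following are equivalent.
\begin{enumerate}
\item $L(1/2,\Pi)\neq0$, and $L(s,\Pi,\wedge^2)$ has a pole at $s=1$.
\item The period over $\Res_{k'/k}\GL_2$ is nonzero on $\Pi$ for some quadratic field extension $k'/k$.
\item It is nonzero for infinitely many $k'$, which may be required to split at any given finite set of places.
\end{enumerate}
\end{thm}

\begin{rmk}
For $\GL_2$, passing from one twist to infinitely many goes back to Vign\'eras \cite{Vi}, combined with Waldspurger's formula. For a pair of classical modular forms it is due to Munshi \cite{Mu}. Radziwi\l\l\ and Yang \cite{RY} obtain nonvanishing twists on $\GL_4$ over $\mathbb Q$, by characters that need not be quadratic. We know of no earlier result like Theorem \ref{main twists} for general cuspidal $\Pi$. The theorem also shows that three elliptic curves over $\mathbb Q$ of analytic rank zero have infinitely many simultaneous quadratic twists of analytic rank zero.
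\end{rmk}

Theorems \ref{main twists} and \ref{main JG} are proved in Section \ref{sec JG}.

\subsubsection{The model $(\GE_6,A_1\times A_5)$}
Let $G=\GE_6$ and $H$ be the groups of \cite[\S8.1]{PWZ}, attached to a quaternion algebra $B$ inside an octonion algebra. Let $\pi$ be a cuspidal representation of $G(\BA)$ with trivial central character. Let $E(\phi,s)$ be the Eisenstein series on $E_7$ induced from $\pi$, and let $\rho$ be a $27$-dimensional fundamental representation of $E_6^{sc}(\BC)$.

\begin{thm}\label{main E6}
\begin{enumerate}
\item If $\CP_H\neq0$ on $\pi$, then $E(\phi,s)$ has a pole at $s=1$ for some $\phi$.
\item If $G$ is split and $\pi$ is generic, then $L(s,\pi,\rho)$ does not vanish at $s=2$. Hence, for every such $\pi$, a nonzero period implies that $L(s,\pi,\rho)$ has a pole at $s=1$.
\end{enumerate}
\end{thm}

In \cite{PWZ}, part (1) is obtained when $\pi$ is generic at a finite place (Theorem 8.1) or $B$ is a division algebra (Remark 8.2). The nonvanishing at $s=2$ is a hypothesis of their Theorem 1.11. We prove Theorem \ref{main E6} in Section \ref{sec E6}.

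\subsection{Organization of the paper and remarks on the proofs}
Section \ref{sec prelim} collects known facts on the metaplectic group, and Section \ref{sec strategy} outlines the arguments. Each later section treats one model.

Our integrals are metaplectic versions of those of Novodvorsky \cite{No} and of Bump and Ginzburg \cite{BG}. The idea of using Novodvorsky's transform on the double cover to study quadratic twists is due to Bump, Friedberg and Hoffstein \cite{BFH90}, who applied it to Eisenstein series. Lemma \ref{euler} is a metaplectic counterpart of the two-variable integral for $\mathrm{GSp}_4$ in \cite{BFG}.

\section{The metaplectic group and the theta correspondence}\label{sec prelim}
\subsection{General notations}
Fix a nontrivial character $\psi$ of $k\backslash\BA$. The roots of $\Sp_{2n}$ are $\pm e_i\pm e_j$ and $\pm2e_i$, with root subgroups $x_\alpha$. Let $N$ be the standard maximal unipotent subgroup and $\delta$ the modulus character of the Borel subgroup. We write $m(g)$, $g\in\GL_n$, for the elements of the Siegel Levi subgroup, and put $z(t)=m(tI_n)$. At a finite place, $\varpi$ is a uniformizer and $q$ is the order of the residue field. We work with smooth vectors throughout.

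Let $\omega$ be the Weil representation of the double cover $\Mp_{2n}(\BA)$ on $\CS(\BA^n)$, normalized by $\omega(x_{2e_i}(b))\Phi(\xi)=\psi(b\xi_i^2)\Phi(\xi)$. It defines a genuine automorphic character $\gamma$ of the cover of the Siegel Levi subgroup by
$$\omega(m(g))\Phi(0)=\gamma(m(g))|\det g|^{1/2}\Phi(0).$$
Genuine functions will always occur in pairs, so we do not distinguish an element from a lift of it.

For $a\in k^\times$, let $\psi_a$ be the character of $[N]$ that sends $x_{e_i-e_{i+1}}(b)$ to $\psi(b)$ and $x_{2e_n}(b)$ to $\psi(ab)$. Let $W_a$ be the corresponding Whittaker coefficient. Whether $W_a$ vanishes on a representation depends only on the square class of $a$.

\subsection{The theta lift of a generic representation}
Let $V$ be the orthogonal sum of $n$ hyperbolic planes and $\langle1\rangle$, and let $G=\SO(V)$. Let $\pi$ be a generic cuspidal representation of $G(\BA)$ with lift $\Pi$. Let $\sigma=\theta_\psi(\pi)$ be its theta lift to $\Mp_{2n}(\BA)$. We quote the following results.

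\begin{prop}\label{theta facts}
The lift $\sigma$ is nonzero if and only if $L(1/2,\pi)\neq0$. In that case it is irreducible and cuspidal, and $W_1\neq0$ on $\sigma$ \cite{Fu,JS,Ya}. It then has the following properties.
\begin{enumerate}
\item If $W_d\neq0$ on $\sigma$, then $L(1/2,\Pi\otimes\chi_d)\neq0$ \cite[Chapter 11]{GRS}.
\item The element $z(-1)$ acts on $\sigma_v$ by $\gamma(z(-1))\epsilon(1/2,\pi_v)$ \cite{GS,AB}.
\item The Langlands exponents of $\sigma_v$ are those of $\pi_v$ \cite{GS,AB}, and they are less than $1/2$ \cite{CKPSS}.
\item For almost all $v$, $\sigma_v$ is the unramified quotient of a principal series induced from $\gamma\cdot(\mu_1\otimes\cdots\otimes\mu_n)$. The numbers $x_i=\mu_i(\varpi)$ and their inverses are the Satake parameters of $\Pi_v$. They satisfy $|x_i^{\pm1}|\leq q^{\kappa}$ for some $\kappa<1/2$ depending only on $n$ \cite{LRS}.
\end{enumerate}
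\end{prop}

\subsection{Local Whittaker functions}
Whittaker functionals on $\sigma_v$ are unique up to scalars (\cite{Sz}, \cite[Chapter 15]{Wa}). By Proposition \ref{theta facts}(3) and the usual asymptotics (\cite[\S6]{CS}, \cite[\S15.2]{Wa}), there is $\kappa_v<1/2$ such that every Whittaker function satisfies
\begin{equation}\label{gauge}
|W(tu)|\ll_M\delta^{1/2}(t)\,|t_1\cdots t_n|^{-\kappa_v}\prod_{\alpha\text{ simple}}(1+|\alpha(t)|)^{-M}
\end{equation}
for all $M$. Here $t=m(t_1,\dots,t_n)$ and $u$ lies in a compact set.

Let $\ch_\lambda$ be the character of $\Sp_{2n}(\BC)$ evaluated at $(x_1,\dots,x_n)$, defined for all $\lambda\in\BZ^n$ by Weyl's formula. It vanishes when $\lambda+(n,\dots,1)$ has a zero entry or two entries with the same absolute value. Put $r=q^{-1/2}$. For almost all $v$, the normalized spherical $\psi_1$-Whittaker function vanishes at $\varpi^\lambda$ unless $\lambda$ is dominant. For dominant $\lambda$, the formula of \cite{BFH91} reads
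\begin{equation}\label{BFH}
W(\varpi^\lambda)=\gamma(\varpi^\lambda)\,\delta^{1/2}(\varpi^\lambda)\sum_{I\subset\{1,\dots,n\}}(-r)^{|I|}\,\ch_{\lambda-e_I},\qquad e_I=\sum_{i\in I}e_i.
\end{equation}

\subsection{Periods and Fourier coefficients}
Let $\beta$ be a nondegenerate quadratic form on $k^n$. For $\varphi\in\sigma$, let $\varphi_\beta$ be its Fourier coefficient along the Siegel unipotent radical. For a unitary automorphic character $\chi$ of $\SO(\beta)$, put
$$\CB_{\beta,\chi}(\varphi)=\int_{[\SO(\beta)]}\varphi_\beta(m(h))\,\gamma(m(h))^{-1}\chi(h)\,dh.$$
The following lemma is a standard computation.

\begin{lem}\label{period transfer}
The form $\CB_{\beta,\chi}$ is nonzero on $\sigma$ if and only if $V=V_1\oplus V_2$ with $V_2\simeq\beta$ and $\CP_{H,\chi}\neq0$ on $\pi$, where $H=\SO(V_1)\times\SO(V_2)$.
\end{lem}

\begin{proof}
The $\beta$-th coefficient of the theta kernel is the sum over those $\xi\in V(k)^n$ that induce the form $\beta$. By Witt's theorem, this set is empty or a single $G(k)$-orbit with stabilizer $\SO(V_1)$. Right translation of $\xi$ by $\SO(\beta)$ is left translation by $\SO(V_2)$. Hence
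$$\CB_{\beta,\chi}(\theta(\phi,\Phi))=\int_{\SO(V_1)(\BA)\backslash G(\BA)}\Phi(g^{-1}\xi)\,\CP_{H,\chi}(\pi(g)\phi)\,dg.$$
The orbit of $\xi$ is closed in $V(\BA)^n$, so $\Phi$ can be concentrated near any of its points. The lemma follows.
\end{proof}

\section{The strategy of the proof}\label{sec strategy}
The residue method deduces a pole of an Eisenstein series from a nonzero period. For Theorem \ref{main SO5} we argue in the other direction. We integrate $\varphi\in\sigma$ over $\SL_2\times\SL_2$ against two Eisenstein series of half-integral weight. When their parameters agree, the integral unfolds to $\CB_{\beta,\chi}$. The residue of one series is a theta function, and the residual integral is an Euler product that does not vanish at the relevant point. So the integral has a pole, and $\CB_{\beta,\chi}\neq0$, unless the residues coming from the two series cancel. Cancellation would force a local invariant form to exist at every place.

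For Theorem \ref{main twists} we use a meromorphic integral that unfolds to a sum of Euler products, one for each square class $d$ with $W_d\neq0$. If only one class occurred, the integral would vanish at the zeros of each local factor. The extra terms in \eqref{BFH} create such zeros, and a nonzero meromorphic function cannot have that many.

For Theorem \ref{main E6}(1) we keep the truncation formula of \cite{PWZ}. In place of genericity, we use a constraint on infinitesimal characters.

\section{The model $(\SO_{2n+1},\SO_{n+1}\times\SO_n)$}\label{sec SO}
\subsection{The result}
Until Section \ref{sec family} we take $n=2$. Let $G_i\simeq\SL_2$ be the subgroup of $\Sp_4$ with roots $\pm2e_i$, and put $N_i=x_{2e_i}$. Let $\beta$ be the hyperbolic form whose character is $\psi$ on $x_{e_1+e_2}$ and is trivial on $N_1N_2$. Then $\SO(\beta)=\{\mathrm{diag}(t,t^{-1})\}$. We write $\CB_\chi=\CB_{\beta,\chi}$.

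\begin{thm}\label{Mp4}
Assume \eqref{cond} and one of the conditions (a), (b), (c). Then $\CB_\chi\neq0$ on $\sigma$.
\end{thm}

\begin{prop}
Theorem \ref{Mp4} implies Theorem \ref{main SO5}.
\end{prop}

\begin{proof}
By Lemma \ref{period transfer}, only the necessity of \eqref{cond} remains. If $\CB_\chi\neq0$, then $\sigma\neq0$, so $L(1/2,\pi)\neq0$. The central element $z(-1)$ lies in $\SO(\beta)(k_v)$ for each $v$. Proposition \ref{theta facts}(2) then gives $\epsilon(1/2,\pi_v)=\chi_v(-1)$.
\end{proof}

We now assume \eqref{cond}.

\subsection{An integral in two variables}
Let $I(s,\chi)$ be the space of functions on $\Mp_2(\BA)$ that transform on the left under the Borel subgroup by $\gamma^{-1}\chi|\cdot|^{s+1}$. Let $E(f,s)$ be the Eisenstein series of a flat section $f$. If $\chi^2\neq1$, it is holomorphic at $s=1/2$. If $\chi=\chi_d$, it has at most a simple pole there. The residue then maps $I(1/2,\chi_d)$ onto the space of theta functions isomorphic to $\otimes_v\bar\omega^+_{d,v}$ \cite{GPS}. Here $\omega^+_{d,v}$ is the even Weil representation for the character $\psi(d\,\cdot)$, and we omit $d$ when $d=1$.

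For $\varphi\in\sigma$, $f_1\in I(s_1,\chi)$ and $f_2\in I(s_2,1)$, put
$$\CI(s_1,s_2)=\int_{[G_1\times G_2]}\varphi(g_1g_2)\,E(g_1,f_1,s_1)\,E(g_2,f_2,s_2)\,dg_1\,dg_2.$$
This is meromorphic on $\BC^2$, because $\varphi$ is rapidly decreasing.

\begin{lem}\label{diagonal}
If $\CB_\chi=0$ on $\sigma$, then $\CI(s,s)=0$ identically.
\end{lem}

\begin{proof}
Let $\re(s)$ be large and unfold both series. The constant term of $\varphi$ along $N_1N_2$ is $\sum_{b\in k}\varphi_{b\beta}$, and the term $b=0$ vanishes by cuspidality. On $m(t_1,t_2)$ times a compact set, the sum of the absolute values of the terms is
$$O\big(\max(1,|t_1t_2|^{-M_0})\max(1,|t_1|,|t_2|)^{-M}\big)$$
for some $M_0$ and all $M$. So the unfolded integral converges absolutely.

The rational diagonal torus permutes the nonzero $b$ transitively, with stabilizer $\SO(\beta)(k)$. Thus
$$\CI(s,s)=\int_{\SO(\beta)(k)N_1(\BA)N_2(\BA)\backslash(G_1\times G_2)(\BA)}\varphi_\beta(g_1g_2)f_1(g_1)f_2(g_2)\,dg_1\,dg_2.$$
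The Weil representation of $\Mp_4$ restricts to the tensor product of those of the two factors, so the character $\gamma$ of $\Mp_4$ restricts to $\gamma\otimes\gamma$. Hence $f_1f_2$ transforms under $m(t,t^{-1})$ by $\gamma^{-1}\chi(t)$. The inner integral over $[\SO(\beta)]$ is therefore $\CB_\chi$ of a translate of $\varphi$.
\end{proof}

Write $\Res_{s_2=1/2}E(f_2,s_2)=\overline{\theta(\Phi)}$, where $\Phi$ is even at every place, and put
$$R(s)=\Res_{s_2=1/2}\,\CI(s,s_2).$$
For a local $\psi_1$-Whittaker function $W$, define
$$R_v(s)=\int_{(N_1\backslash G_1)(k_v)}\int_{(N_2\backslash G_2)(k_v)}W(g_1g_2)\,f_{1,v}(g_1)\,\overline{\omega(g_2)\Phi_v(1)}\,dg_2\,dg_1.$$

\begin{lem}\label{euler}
For factorizable data and a sufficiently large finite set of places $S$,
$$R(s)=\frac{L^S(s+\frac12,\Pi,\wedge^2\otimes\chi)}{L^S(s+\frac12,\chi)\,\zeta_k^S(2s+1)}\prod_{v\in S}R_v(s).$$
The quotient of L-functions does not vanish at $s=1/2$. In case (b) it has a pole there.
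\end{lem}

\begin{proof}
Unfold $E(f_1,s)$ for large $\re(s)$. The group $N_1$ is the center of the unipotent radical $U'$ of the Klingen parabolic subgroup. Expand the constant term of $\varphi$ along $N_1$ in characters of $[U'/N_1]$. The trivial character contributes zero by cuspidality. The other characters form one orbit under $\{m(t,1):t\in k^\times\}\times G_2(k)$. The stabilizer of $\psi_1|_{U'}$ in this group is $z(k^\times)N_2(k)$.

Integrating over $[N_2]$ against $\overline{\theta(\Phi)}$ gives $\sum_{\xi\in k}W_{\xi^2}(g_1g_2)\overline{\omega(g_2)\Phi(\xi)}$. The term $\xi=0$ vanishes by cuspidality, and $z(k^\times)$ permutes the others simply transitively. Hence $R(s)=\prod_vR_v(s)$.

Let $v\notin S$ and put $y=\chi_v(\varpi)q^{-s-1/2}$. The Iwasawa decomposition and \eqref{BFH} give
$$R_v(s)=\sum_{a\geq b\geq0}y^ar^{a-b}\Big[(\ch_{(a,b)}-r\,\ch_{(a,b-1)})-r(\ch_{(a-1,b)}-r\,\ch_{(a-1,b-1)})\Big].$$
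Since $\ch_{(*,-1)}=0$, the sum over $b$ telescopes to $\ch_{(a,a)}-r\,\ch_{(a-1,a)}=\ch_{(a,a)}$. This is the character of the harmonic polynomials of degree $a$ on the $5$-dimensional representation $\wedge_0^2$ of $\Sp_4(\BC)$. So $R_v(s)=(1-y^2)\det(1-y\wedge_0^2(x))^{-1}$, which gives the formula.

If $\chi=1$, the numerator has a pole of order $\nu$ at $s=1/2$, where $\nu$ is the number of summands of $\Pi$, and the denominator has a simple pole. If $\chi\neq1$, the denominator is finite, and the numerator does not vanish by \cite{Sh81,Sh97}.
\end{proof}

\subsection{The local results}
\begin{lem}\label{local nonzero}
For every place $v$, the integral $R_v(s)$ converges absolutely near $s=1/2$. At $s=1/2$ it defines a nonzero continuous $(G_1\times G_2)(k_v)$-invariant form on $\sigma_v\otimes I(1/2,\chi_v)\otimes\bar\omega_v^+$.
\end{lem}

\begin{proof}
Write the torus element as $m(ut,t)$. At $s=1/2$, \eqref{gauge} bounds the integrand, including the modulus factor, by $|u|^{3/2-\kappa_v}|t|^{1-2\kappa_v}$ times a rapidly decreasing function of $(u,t)$. This gives convergence and continuity.

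Suppose that $R_v(1/2)=0$ for all data. Use the coordinates
$$g_1g_2=z(t)\,m(u,1)\,x_{-2e_2}(c)\,x_{-2e_1}(b).$$
The function $b\mapsto f_{1,v}(x_{-2e_1}(b))$ can be any test function. So the integral over $(t,u,c)$ vanishes at $b=0$. Translating $W$ by $x_{e_1-e_2}(p)x_{e_1+e_2}(p')$ multiplies its integrand by $\psi(up\pm ucp')$. By Fourier inversion, the integral over $t$ vanishes at $(u,c)=(1,0)$. That is,
$$\int_{k_v^\times}W(z(t))\gamma(z(t))^{-1}\chi_v(t)|t|^{-2}\,\overline{\Phi_v(t)}\,d^\times t=0$$
for all $W$ and all even $\Phi_v$. By \eqref{cond} and Proposition \ref{theta facts}(2), the factor in front of $\overline{\Phi_v(t)}$ is even in $t$. Hence $W(1)=0$ for all $W$, which is absurd.
\end{proof}

\begin{lem}\label{local obstruction}
Let $v$ be a finite place. Suppose that $\sigma_v\otimes\bar\omega^+_{d,v}\otimes\bar\omega^+_v$ has a nonzero $(G_1\times G_2)(k_v)$-invariant linear form.
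\begin{enumerate}
\item If $d=1$, the parameter of $\pi_v$ is a sum of two $2$-dimensional symplectic representations.
\item If $v$ is as in Proposition \ref{theta facts}(4), then $\Pi_v\simeq\Pi_v\otimes\chi_{d,v}$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $F=k_v$ and drop the subscript $v$.

(1) The form gives a nonzero map $\sigma\to\omega^+\otimes\omega^+$. The Weil representation $\CS(V)\otimes\CS(V)$ of $\Mp_4\times\SO(V)$ surjects onto $\sigma\otimes\pi$. We obtain a nonzero $\SO(V)$-map $\Sigma\otimes\Sigma\to\pi$, where $\Sigma$ is the space of $\SL_2$-coinvariants of $\CS(V)\otimes\bar\omega$.

Now $\CS(V)\otimes\bar\omega$ is the Weil representation of $\SL_2\times\mathrm O(3,3)$, because $V\oplus\langle-1\rangle$ is split. By Rallis's theorem on coinvariants \cite[Chapitre 3, IV]{MVW}, $\Sigma$ embeds in the representation of $\mathrm O(3,3)$ unitarily induced from the trivial character of the Siegel parabolic subgroup. That representation is unitary and admissible, so $\Sigma$ is also a quotient of it.

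Under $\mathrm{Spin}(V)=\Sp_4$, each of the two families of maximal isotropic subspaces is a copy of $\mathbb P(F^4)$. The smooth half-densities on $\mathbb P(F^4)$ form a quotient of $\CS(F^4)$, by the map $\Phi\mapsto\int\Phi(t\,\cdot)|t|^2d^\times t$. So there is a nonzero $\Sp_4(F)$-map $\CS(F^4\oplus F^4)\to\pi$. Its source is the Weil representation of $\Sp_4\times\mathrm O(2,2)$.

Thus $\pi$, as a representation of $\mathrm{PGSp}_4(F)$, is the theta lift of a representation $\tau_1\boxtimes\tau_2$ of $\mathrm{GSO}(2,2)$, where each $\tau_i$ is a representation of $\mathrm{PGL}_2(F)$. By \cite{GT}, the parameter of $\pi$ is the sum of those of $\tau_1$ and $\tau_2$.

(2) We may assume that $d$ is not a square in $F$. Let $\tau=\mu_1\times\mu_2$, an irreducible principal series of $\GL_2(F)$. Then $\sigma$ is a quotient of the representation induced from $\gamma\tau$ on the Siegel parabolic subgroup. The group $G_1\times G_2$ has two orbits on Lagrangian planes: the sums of two lines, and the graphs of anti-isometries. One of them must support an invariant form.

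The closed orbit has the product of the two Borel subgroups as stabilizer. The unnormalized Jacquet module of $\bar\omega_d^+$ is $\gamma^{-1}\chi_d|\cdot|^{1/2}$. Comparing the actions of $z(t)$ gives $\mu_1\mu_2\chi_d(t)|t|^{3+1}=|t|^4$. So $\mu_1\mu_2=\chi_d$.

The open orbit has a diagonal $\SL_2$ as stabilizer. It acts on $\bar\omega_d\otimes\bar\omega$ by the Weil representation of a binary form with discriminant character $\chi_d$. This form is anisotropic, so the normalized Jacquet module of its Weil representation is $\chi_d$. A constituent of $\tau^\vee|_{\SL_2}$ can therefore be a quotient of it only if $\mu_1\mu_2^{-1}=\chi_d$.

In both cases the multiset $\{\mu_1^{\pm1},\mu_2^{\pm1}\}$ is stable under multiplication by $\chi_d$.
\end{proof}

\subsection{The proof of Theorem \ref{Mp4}}
Suppose that $\CB_\chi=0$ on $\sigma$. The function
$$A(u_1,u_2)=u_1u_2\,\CI(\tfrac12+u_1,\tfrac12+u_2)$$
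is holomorphic near the origin, and $A(u,0)=uR(\frac12+u)$. By Lemma \ref{diagonal}, $A(u,u)=0$. Hence
\begin{equation}\label{cancel}
A(0,0)=0,\qquad\partial_1A(0,0)=-\partial_2A(0,0).
\end{equation}
The first equation says that $R$ is holomorphic at $1/2$ for all data. In case (b), this contradicts Lemmas \ref{euler} and \ref{local nonzero}. In the other cases, the same lemmas show that $\partial_1A(0,0)=R(1/2)$ is a nonzero multiple of $\prod_{v\in S}R_v(1/2)$, which is not identically zero.

If $\Res_{s=1/2}E(f_1,s)=0$, then $A(0,u_2)=0$, and so $R(1/2)=0$ by \eqref{cancel}. When $\chi^2\neq1$ this applies to every $f_1$, and we have a contradiction. When $\chi=\chi_d$, it shows that at every finite place the nonzero form $R_v(1/2)$ factors through the quotient $\bar\omega^+_{d,v}$ of $I(1/2,\chi_v)$. In case (a), this contradicts Lemma \ref{local obstruction}(1). In case (c), Lemma \ref{local obstruction}(2) and strong multiplicity one give $\Pi\simeq\Pi\otimes\chi$, again a contradiction. \qed

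\subsection{The proof of Theorem \ref{main family}}\label{sec family}
If $\pi\otimes\chi_d$ is distinguished, then $L(1/2,\pi\otimes\chi_d)\neq0$ by \cite[Theorem 1.2]{PWZ}. Conversely, assume that this value is nonzero, and put $\psi'=\psi(d\,\cdot)$. By Proposition \ref{theta facts}, both $\sigma=\theta_\psi(\pi)$ and $\sigma'=\theta_{\psi'}(\pi\otimes\chi_d)$ are irreducible and cuspidal.

For $v\in S$ we have $\sigma_v\simeq\sigma'_v$, since $d$ is a square in $k_v$. For $v\notin S$, replacing $\psi$ by $\psi'$ twists the parameters of genuine representations by $\chi_d$ \cite[\S12]{GS}. So $\sigma_v$ and $\sigma_v'$ have the same parameter relative to $\psi$. It is a sum of characters, so its packet has one element. Thus $\sigma\simeq\sigma'$.

Representations with a generic parameter occur at most once in the genuine discrete spectrum of $\Mp_{2n}$ \cite{GI}. Hence $\sigma=\sigma'$. By Lemma \ref{period transfer}, some $\CB_{\beta,1}$ is nonzero on $\sigma$. The restriction of $\gamma$ to $\SL_n$ does not depend on $\psi$, so relative to $\psi'$ this is the form $\CB_{\beta/d,1}$ on $\sigma'$. The same lemma shows that $\pi\otimes\chi_d$ is distinguished. The last assertion follows from Theorem \ref{main twists}. \qed

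\section{The Jacquet--Guo model}\label{sec JG}
\subsection{The result}
In this section $n=2$ or $3$. Let $\pi$ be a generic cuspidal representation of $\SO_{2n+1}(\BA)$ with $L(1/2,\pi)\neq0$, and let $\sigma=\theta_\psi(\pi)$.

\begin{thm}\label{many classes}
Let $S$ be a finite set of places. There are infinitely many classes $d\in k^\times/k^{\times2}$, trivial at all $v\in S$, such that $W_d\neq0$ on $\sigma$.
\end{thm}

\begin{prop}
Theorem \ref{many classes} implies Theorems \ref{main twists} and \ref{main JG}.
\end{prop}

\begin{proof}
Theorem \ref{main twists} follows from Proposition \ref{theta facts}(1). In Theorem \ref{main JG}, (3) clearly implies (2), and (2) implies (1) by \cite[Theorem 1.8]{PWZ}.

Assume (1). The theta lift of $\Pi$ from $\mathrm{PGSO}_6=\mathrm{PGL}_4$ to $\mathrm{PGSp}_4=\SO_5$ is the generic cuspidal representation $\pi$ with lift $\Pi$. Take a nonsquare $d$ from Theorem \ref{many classes}, and put $k'=k(\sqrt d)$. By \cite{Fu}, the coefficient $W_d$ of a theta lift is an adelic integral of Bessel periods of $\pi$, attached to $k'$ and the trivial character. So this Bessel period is nonzero on $\pi$. By \cite[\S13]{PT}, it is in turn an adelic integral of periods of $\Pi$ over $\Res_{k'/k}\GL_2$. This proves (3).
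\end{proof}

\subsection{The global integral}
Let $U$ be generated by the root subgroups whose roots are positive on $(n-1,n-3,\dots,1-n)$. These roots are
\begin{align*}
n=2:&\quad e_1-e_2,\ 2e_1,\ -2e_2;\\
n=3:&\quad e_1-e_2,\ e_2-e_3,\ e_1-e_3,\ 2e_1,\ e_1+e_2,\ -e_2-e_3,\ -2e_3.
\end{align*}
Let $\psi_U$ be the character of $[U]$ that is $\psi$ on each $x_{e_i-e_{i+1}}$ and trivial on the other root subgroups. Let $\varphi^U$ be the corresponding Fourier coefficient of $\varphi\in\sigma$.

If $n=2$, put $J=\{z(t)\}$ and $N_J=1$. If $n=3$, the group $U$ is the radical of a parabolic subgroup with Levi factor $\GL_2\times\SL_2$. The stabilizer of $\psi_U$ in this Levi factor is a diagonal subgroup $J\simeq\SL_2$. It has the maximal torus $\{z(t)\}$, and its positive root subgroup $N_J$ lies diagonally in $x_{e_1+e_3}x_{2e_2}$. The standard representation of $\Sp_6$ restricts to three copies of that of $J$, so the preimage of $J$ is $\Mp_2$.

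In both cases $\varphi^U$ is rapidly decreasing on $[J]$. Indeed, $U$ fixes pointwise the plane spanned by the weight vectors of weights $e_1$ and $-e_n$. The group $J$ acts faithfully on this plane, through $\SL_2$. So an element far out in $[J]$ makes a rational vector of this plane short, uniformly along $[U]$.

The global root number of $\pi$ is $1$. We may therefore choose a unitary Hecke character $\eta$ with $\eta_v(-1)=\epsilon(1/2,\pi_v)$ for all $v$. Let $f_s$ be a smooth holomorphic section on the cover of $J(\BA)$ satisfying
$$f_s(uz(t)g)=\gamma(z(t))^{-1}\eta(t)|t|^{s+n-2}f_s(g),\qquad u\in N_J(\BA).$$
Put $E(f_s)=f_s$ if $n=2$. If $n=3$, let $E(f_s)$ be the Eisenstein series of $f_s$; see \cite{La} for its continuation when $f_s$ is only smooth. The integral
$$Z(s,\varphi,f)=\int_{[J]}\varphi^U(g)E(g,f_s)\,dg$$
is entire if $n=2$, and meromorphic if $n=3$.

Put $Y_2=x_{-2e_n}$ and $X_2=x_{e_{n-1}+e_n}$. For $n=3$, put $Y_1=x_{-e_2-e_3}$ and $X_1=x_{e_1+e_3}$. For $n=2$, let $Y_1$ and $X_1$ be trivial. Put $Y=Y_2Y_1$.

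\begin{lem}\label{unfold}
For large $\re(s)$,
$$Z(s,\varphi,f)=\frac12\sum_{d\in k^\times/k^{\times2}}\int_{N_J(\BA)\backslash J(\BA)}\int_{Y(\BA)}W_d(yg)f_s(g)\,dy\,dg.$$
\end{lem}

\begin{proof}
This is the unfolding of \cite{No,BG}. It involves only unipotent and rational elements, so it is valid on the cover. We recall the steps.

Unfolding $E$ produces the coefficient of $\varphi$ along $UN_J$. The commutator of $X_1$ and $Y_1$ lies in $x_{e_1-e_2}$. That of $X_2$ and $Y_2$ lies in $x_{e_{n-1}-e_n}x_{2e_{n-1}}$. In both cases $\psi_U$ makes the commutator a perfect pairing. We may therefore exchange $Y_1$ for $X_1$, and then $Y_2$ for $X_2$ \cite[Lemma 7.1]{GRS}.

The inner integral is now over all the positive root subgroups except $x_{2e_n}$. Expand along $x_{2e_n}$. The constant term vanishes by cuspidality, and we get
$$\int_{[N_J]}\varphi^U(ug)\,du=\int_{Y(\BA)}\sum_{a\in k^\times}W_a(yg)\,dy.$$
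The function $\sum_a|W_a|$ has moderate growth. On $z(t)y$ it decreases rapidly in $y$ and as $|t|\to\infty$, by smoothness along $X_1$, $X_2$ and $x_{2e_n}$. This gives absolute convergence for large $\re(s)$. Finally, $z(k^\times)$ acts on the index $a$ by squares, with kernel $\{\pm1\}$.
\end{proof}

Each term of this sum is a product of local integrals. For a local $\psi_d$-Whittaker functional $\ell$, they are
$$Z_v(s,\ell,\varphi_v,f_v)=\int_{(N_J\backslash J)(k_v)}\int_{Y(k_v)}\ell(yg\varphi_v)f_{v,s}(g)\,dy\,dg.$$

\subsection{The local integrals}
\begin{lem}\label{test data}
Let $v$ be any place. There are finitely many pairs $(\varphi_j,f_j)$ such that the sum $\sum_jZ_v(s,\ell,\varphi_j,f_j)$ has the following properties.
\begin{enumerate}
\item It vanishes for every $\psi_d$-Whittaker functional $\ell$ with $d\notin k_v^{\times2}$.
\item For a nonzero $\psi_1$-Whittaker functional it is a nonzero entire function, and it is constant if $v$ is finite.
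\end{enumerate}
\end{lem}

\begin{proof}
We first show that for every $\varphi'\in\sigma_v$ there are pairs, independent of $\ell$ and $d$, with
\begin{equation}\label{mellin}
\sum_jZ_v(s,\ell,\varphi_j,f_j)=\int_{k_v^\times}\ell(z(t)\varphi')\gamma(z(t))^{-1}\eta_v(t)|t|^{s-3n+4}\,d^\times t.
\end{equation}
For any root subgroup, a smooth vector is a finite sum of convolutions of smooth vectors with test functions on that subgroup. At archimedean places this is the theorem of Dixmier and Malliavin \cite{DM}.

Write $\varphi'=\sum_i\xi_i*\varphi_i'$ along $Y_2$. Translating a vector $\varphi$ by $X_2(b)$ multiplies $\ell(z(t)Y_2(c)\varphi)$ by $\psi(\pm bc)$. Convolve each $\varphi_i'$ along $X_2$ with the inverse Fourier transform of $\xi_i$, and add the results. This gives a vector $\varphi''$ with
$$\int_{Y_2}\ell(z(t)y_2\varphi'')\,dy_2=\ell(z(t)\varphi').$$
Similarly, translation by $X_1(b)$ multiplies $\ell(z(t)y_2Y_1(c)\varphi)$ by $\psi(\pm bc)$. The same step then gives $\varphi'''$ with $\int_Y\ell(z(t)y\varphi''')\,dy=\ell(z(t)\varphi')$.

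If $n=3$, write $\varphi'''=\sum_j\xi_j*\varphi_j$ along the negative root subgroup of $J$. Let $f_j$ be the section that is supported on the open cell and restricts to $\xi_j$ on this subgroup. If $n=2$, take the single vector $\varphi'''$. Conjugation by $z(t)$ changes the measure on $Y$ by $|t|^{-2(n-1)}$, and the modulus character of $J$ contributes $|t|^{-2(n-2)}$. This proves \eqref{mellin}.

Now choose a vector $\varphi^0$ on which the $\psi_1$-functional is nonzero. Choose a test function $\xi\geq0$ supported in a small neighborhood of $1$ in $k_v^{\times2}$. Convolving $\varphi^0$ along $x_{2e_n}$, we obtain $\varphi'$ with
$$\ell(z(t)\varphi')=\xi(dt^2)\,\ell(z(t)\varphi^0)$$
for every $\psi_d$-functional $\ell$. This gives (1). For $d=1$, the integrand in \eqref{mellin} is supported near $t=\pm1$. It is even, by the choice of $\eta$ and Proposition \ref{theta facts}(2). This gives (2).
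\end{proof}

Next, let $d=1$ and let all data at $v$ be unramified. Invariance under the integral points of $X_1$, and then of $X_2$, shows that $W(z(t)y)=0$ unless $y$ is integral. So $Z_v$ is the right side of \eqref{mellin} for the spherical vector. When $\lambda=(l,\dots,l)$, a subset $I$ contributes to \eqref{BFH} only if it is a final segment of $\{1,\dots,n\}$. Also $\delta^{1/2}(z(t))=|t|^{3n-3}$ for $n=2,3$. Hence
\begin{equation}\label{unram}
Z_v=F_v\big(\eta_v(\varpi)q^{-s-1}\big),\qquad F_v(y)=\sum_{l\geq0}a_l(r)y^l,\qquad a_l(r)=\sum_{j=0}^n(-r)^j\,\ch_{(l^{n-j},(l-1)^j)}.
\end{equation}
Here exponents in a weight denote repeated entries.

\begin{lem}\label{zero}
The function $F_v$ is rational. There is a constant $C$, depending only on $n$, such that for large $q$ it has a zero $y_0$ with $q^{n/2-1/4}\leq|y_0|\leq q^C$.
\end{lem}

\begin{proof}
Define $a_l(r)$ by \eqref{unram} for all $l\in\BZ$. After adding $(n,\dots,1)$, the entries of the $j$-th weight are the elements of $\{l,\dots,l+n\}$ other than $l+j$. Three facts follow.
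\begin{itemize}
\item $a_0(r)=1$, since only $j=0$ removes the entry $0$.
\item $a_l(r)=0$ for $-n<l<0$, since the entries then include $0$ or both of $\pm1$.
\item $a_{-n-l}(r)=\pm r^na_l(1/r)$ with a sign independent of $l$, as one sees by negating the entries and reversing their order.
\end{itemize}

Put $D(y)=\prod(1-x_1^{\pm1}\cdots x_n^{\pm1}y)$, the product over all $2^n$ choices of signs. It is monic of degree $2^n$. For $x$ in general position, Weyl's formula writes $a_l(r)$ as a linear combination of the sequences $(x_1^{\pm1}\cdots x_n^{\pm1})^l$. So $D(y)\sum_{l\in\BZ}a_l(r)y^l=0$ as a formal series, and by continuity this holds for all $x$. Therefore $A=DF_v$ is a polynomial, and
$$A(y)=-D(y)\sum_{l<0}a_l(r)y^l=\mp r^ny^{-n}D(y)\big(1+a_1(1/r)y^{-1}+\cdots\big).$$
It follows that
$$\sum_{A(y)=0}y\ -\sum_{D(y)=0}y\ =\ -a_1(1/r),$$
with roots counted by multiplicity.

We have $\ch_{(1^i,0^{n-i})}=O(q^{i\kappa})$ with $\kappa<1/2$. So the term $j=n$ dominates $a_1(1/r)$, and $|a_1(1/r)|=q^{n/2}(1+o(1))$. The roots of $D$ have absolute value at most $q^{n\kappa}$. Hence for large $q$, the polynomial $A$ has a root $y_0$ with $|y_0|\geq2^{-n-1}q^{n/2}$, and $y_0$ is not a root of $D$.

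Finally, the coefficients of $A$ are fixed Laurent polynomials in $r$ and the $x_i$, and the leading one is $\mp r^n$. This gives the upper bound.
\end{proof}

\subsection{The proof of Theorem \ref{many classes}}
Suppose that there are only finitely many such classes. After enlarging $S$, we may assume that $d=1$ is the only one. We may also assume that $S$ contains the archimedean places and that \eqref{unram} holds outside $S$.

Take the data of Lemma \ref{test data} at the places of $S$, and unramified data elsewhere. Let $Z(s)$ be the resulting finite sum of global integrals. In Lemma \ref{unfold}, only the term $d=1$ survives. So $Z(s)$ is meromorphic, and for large $\re(s)$ it is a convergent Euler product that is not identically zero.

Let $v\notin S$. Define $Z^{(v)}(s)$ in the same way, but with the data of Lemma \ref{test data} at $v$ as well. Comparing Euler products gives
\begin{equation}\label{compare}
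Z(s)=c_v\,F_v\big(\eta_v(\varpi)q^{-s-1}\big)\,Z^{(v)}(s)
\end{equation}
for a constant $c_v\neq0$. This is an identity of meromorphic functions. Consider the compact set
$$K=\{s\in\BC:\ -C-1\leq\re(s)\leq-3/2,\ |\mathrm{Im}(s)|\leq1\}.$$

We claim that the poles of $Z^{(v)}$ in $K$ lie in a finite set that does not depend on $v$. For $n=2$ there are no poles. For $n=3$, we have $E(f_s)=E(M(s)f_s)$, where $M(s)$ is the intertwining operator. The series on the right converges absolutely for $\re(s)<-1$. So the poles in $K$ are poles of $M(s)f_s$.

Replacing the unramified section at $v$ by a section $f_{v,s}$ replaces the $v$-component of $M(s)f_s$ by
$$\frac{L(2s+1,\eta_v^2)}{L(2s,\eta_v^2)}M_v(s)f_{v,s}.$$
The poles of this expression have real part $0$ or $-1/2$. So the poles of $Z^{(v)}$ in $K$ are among those of the finitely many sections $M(s)f_s$ used to define $Z$. This proves the claim.

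By Lemma \ref{zero}, for large $q$ the factor $F_v$ in \eqref{compare} vanishes on a progression
$$s_0+\frac{2\pi i}{\log q}\BZ,\qquad -C-1\leq\re(s_0)\leq-7/4.$$
At least $(\log q)/\pi-1$ of these points lie in $K$. By the claim, $Z$ vanishes at all of them, apart from a number of exceptions bounded independently of $v$. Letting $q\to\infty$, we find that $Z$ has infinitely many zeros in $K$. This is impossible for a nonzero meromorphic function. \qed

\section{The model $(\GE_6,A_1\times A_5)$}\label{sec E6}
\subsection{The truncated period}
Let $\ul G$ be the simply connected group of type $E_7$ of \cite[\S8.1]{PWZ}. Let $\ul P$ be its parabolic subgroup of type $E_6$, with fundamental weight $\varpi_7$. Let $\ul H$ be its symmetric subgroup of type $D_6\times A_1$. Zydor's relative truncation gives the following formula, for every cuspidal $\pi$ \cite[Theorem 2.7 and \S8.3]{PWZ}:
\begin{equation}\label{trunc}
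\int_{[\ul H]}\Lambda^{T,\ul H}E(h,\phi,s)\,dh=\CP_{\mathrm{reg}}(E(\phi,s))+\sum_Q\sum_\pm\frac{e^{(\pm s+c_Q)\langle\varpi_Q,T\rangle}}{\pm s+c_Q}\,\ell_Q(M_{Q,\pm}(s)\phi).
\end{equation}
Its terms have the following properties.
\begin{itemize}
\item The left side is holomorphic wherever $E(\phi,s)$ is.
\item The regularized period $\CP_{\mathrm{reg}}$ is $\ul H(\BA)$-invariant.
\item The group $Q$ is $\ul P$ or, when $B$ is split, possibly one further conjugate $\ul P'$. We have $c_{\ul P}=-1$ and $c_{\ul P'}=5/3$.
\item The functions $M_{Q,\pm}(s)\phi$ are the two parts of the constant term along $Q$, and $M_{\ul P,+}$ is the identity.
\item Each $\ell_Q$ is a convergent period on the Levi factor of $Q$, integrated over a maximal compact subgroup of $\ul H(\BA)$. The form $\ell_{\ul P}$ is nonzero if $\CP_H\neq0$ on $\pi$.
\end{itemize}

\begin{lem}\label{reg}
For every cuspidal $\pi$, we have $\CP_{\mathrm{reg}}(E(\phi,s))=0$.
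\end{lem}

\begin{proof}
Fix an embedding $k\to\BC$, and let $(\mathfrak g,\mathfrak h)$ be the resulting complex symmetric pair. It has type EVI, so the black nodes of its Satake diagram are $\alpha_2,\alpha_5,\alpha_7$ in Bourbaki's numbering. Let $\rho_0$ be their half-sum and let $\mathfrak a^*$ be their orthogonal complement.

Suppose that an element of the center of $U(\mathfrak g)$ has Harish-Chandra image vanishing on $\rho_0+\mathfrak a^*$. Then it lies in $\mathfrak hU(\mathfrak g)$ \cite[Chapter II, \S5]{He}. So a module with an infinitesimal character and a nonzero $\mathfrak h$-invariant linear form has its infinitesimal character in a Weyl translate of $\rho_0+\mathfrak a^*$.

The representation induced from $\pi$ has infinitesimal character $\lambda+s\varpi_7$ for a fixed $\lambda$. If the lemma failed, infinitely many points of this line would lie in one such translate. Some Weyl conjugate $\varpi'$ of $\varpi_7$ would then be orthogonal to $\alpha_2+\alpha_5+\alpha_7$. But this vector has even inner product with every simple root, and inner product $1$ with $\varpi_7$. Since $\varpi'-\varpi_7$ lies in the root lattice, its inner product with $\varpi'$ is odd. This is a contradiction.
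\end{proof}

\subsection{The proof of Theorem \ref{main E6}}
(1) Suppose that every $E(\phi,s)$ is holomorphic at $s=1$. Then so are its constant terms. Since $c_{\ul P'}\neq\pm1$, Lemma \ref{reg} shows that every term of \eqref{trunc} is holomorphic at $s=1$, except possibly the term indexed by $(\ul P,+)$. The residue of that term is $\ell_{\ul P}(\phi)$, so $\ell_{\ul P}=0$. Hence $\CP_H=0$ on $\pi$.

(2) Local L-factors have no zeros, so it is enough to treat $L^S(s,\pi,\rho)$ for a large set $S$. On the real axis, the L-functions of the two $27$-dimensional representations are complex conjugate, so we may use either one.

For suitable $\phi$, unramified outside $S$, the Whittaker coefficient of $E(\phi,s)$ is $L^S(1+s,\pi,\rho)^{-1}$ times an entire function that is nonzero at $s=1$ \cite{Sh81}. Suppose that $L^S(2,\pi,\rho)=0$. Then $E(\phi,s)$ has a pole at $s=1$, and its residue has a nonzero Whittaker coefficient. The residue is square integrable, so it generates a semisimple representation. Hence, for almost all $v$, the irreducible unramified representation of $\ul G(k_v)$ with Satake parameter $c(\pi_v)q^{-\varpi_7}$ is generic.

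The pole also forces $\pi$ to be stable under the relative Weyl element, which acts on $E_6$ by the outer automorphism \cite[IV.3.12]{MW}. So $\rho(c(\pi_v))$ is conjugate to its inverse. It has odd size and determinant $1$, so it has the eigenvalue $1$. Thus some root of the dual group of $\ul G$ takes the value $q$ on $c(\pi_v)q^{-\varpi_7}$. By the Casselman--Shalika formula, an irreducible unramified representation with such a parameter is not generic \cite{CS,Li}. This contradiction proves the nonvanishing at $s=2$. The last assertion now follows from \cite[Theorem 1.11]{PWZ}. \qed

\end{document}
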